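\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill\rule{2mm}{2.5mm}\medskip}
\newcommand{\rs}{\widehat{\mathbb C}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\confdim}{\operatorname{confdim}_{AR}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ep}{\varepsilon}
\begin{document}

\title{Generic attainment of the conformal dimension\\ for carpet Julia sets of real Belyi maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Sierpi\'nski carpet Julia sets of hyperbolic rational maps can attain their Ahlfors regular conformal dimension, and that the attained values are dense in $(1,2)$. The minimizing metrics are Loewner. Among compositions of real Belyi maps, attainment is generic: it holds almost surely for all long random compositions from any finite set containing two explicit maps. This contrasts with coarse conformal dynamics on the sphere, where attainment forces the map to be rational or Latt\`es.
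\end{abstract}

\tableofcontents

\section{Introduction}

A hyperbolic rational map acts on its Julia set $J$ as a coarse expanding conformal (cxc) system \cite{HP1}. Its conformal gauge consists of the Ahlfors regular metrics on $J$ which are quasisymmetrically equivalent to the spherical one. The infimum of their Hausdorff dimensions is the Ahlfors regular conformal dimension $\confdim J$. It can be described as a critical exponent for discrete moduli or energies \cite{Ca,PT}.

When is this infimum a minimum? On the two-sphere, only in the classical cases. Ha\"{\i}ssinsky and Pilgrim \cite{HP2} proved that a cxc map of $S^2$ which attains its conformal dimension is conjugate to a rational map or to a Latt\`es example. The analog for hyperbolic groups is due to Bonk and Kleiner \cite{BK}. They also showed that a minimizing metric of dimension $Q>1$ on the boundary of any hyperbolic group is $Q$-Loewner. The quasiconformal analysis of \cite{HK} then applies, which is the main reason for seeking such metrics.

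Among hyperbolic Julia sets, quasicircles and Cantor sets of circles \cite{HP3} attain their conformal dimension. To our knowledge, no carpet Julia set has been known to do so. Cheeger and Eriksson-Bique \cite{CE}, and Kleiner in unpublished work, constructed Loewner carpets of dimension less than two. They design the metric first and embed the space in the plane afterwards; the problem of finding a Loewner metric on a given planar carpet is singled out in \cite{CE} as very difficult. The combinatorial Loewner property of \cite{BoK} does not suffice \cite{AE1}. Attainment has recently been decided for symmetric Laakso-type spaces \cite{AER}, and disproved for products of Sierpi\'nski carpets \cite{AE2}.

We show that for carpets the rigidity of \cite{HP2} disappears. Let $P=\{-1,1,\infty\}$. A {\em real Belyi map} is a nonconstant real rational function $g$ with $g(P)\subset P$ whose critical values lie in $P$. These maps form a semigroup. It contains the Chebyshev polynomials $T_d$, defined by $T_d(\cos t)=\cos dt$, and the barycentric subdivision map \cite{CFKP}
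$$b(z)=\frac{2(z^2+3)^3}{27(z^2-1)^2}-1\,.$$

\begin{thm}[Attainment is generic]\label{thm:random}
Let $\BB$ be a finite set of real Belyi maps containing $T_2$ and $b$, for instance all those of degree at most $6$. Let $f_1,f_2,\ldots$ be chosen independently according to a probability measure with support $\BB$. Almost surely, for all large $n$, the map $f_n\circ\cdots\circ f_1$ is hyperbolic, and its Julia set is a Sierpi\'nski carpet whose conformal dimension is attained by a Loewner metric.
\end{thm}

There are also explicit examples, with dimensions throughout the possible range. They involve the Latt\`es map $L_N$ of degree $N^2$ recalled in \S\,\ref{ss:patterns}.

\begin{thm}[Attained dimensions are dense]\label{thm:dense}
There is a constant $C_1$ such that, if $N\ge C_1$ and $d\ge C_1\log N$, then the Julia set $J$ of the hyperbolic map $T_d\circ b\circ L_N$ is a Sierpi\'nski carpet whose conformal dimension is attained by a Loewner metric, and
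$$\confdim J=\frac{\log (dN^2)}{\log (dN)}+O\Big(\frac{\log\log N}{\log N}\Big)\,.$$
In particular, the conformal dimensions attained by hyperbolic carpet Julia sets are dense in $(1,2)$.
\end{thm}

Both theorems follow from one criterion, Theorem \ref{thm:crit}, whose hypotheses concern a finite triangulation. It is a sufficient condition and not a classification. Our maps have large degree, and we do not decide the case of $b$ itself.

\subsection{Loewner spaces}\label{ss:loewner}

A metric space is {\em $Q$-regular} if it carries a measure for which balls of radius $r$, up to the diameter, have mass comparable to $r^Q$. It is {\em $Q$-Loewner} if the $Q$-modulus of the curves joining two disjoint nondegenerate continua is bounded below by a positive decreasing function of their relative distance. We use three known facts about a compact connected $Q$-regular space $X$ with $Q>1$.
\begin{enumerate}
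\item[(L1)] Suppose that for each $A>0$ there are $m,L>0$ such that, for any two $R$-balls at distance at most $AR$, the curves of length at most $LR$ joining them have $Q$-modulus greater than $m$. Then $X$ is $Q$-Loewner \cite[Prop.\,3.1]{BK}.
\item[(L2)] If $X$ is $Q$-Loewner, then $\confdim X=Q$ (Tyson; see \cite[Thm.\,15.10]{He}).
\item[(L3)] If in addition $X$ is planar and $Q<2$, then $X$ is a Sierpi\'nski carpet \cite[\S\,1]{CE}.
\end{enumerate}
A hyperbolic Julia set is regular of dimension less than $2$ in the spherical metric \cite{Su}. So if its gauge contains a $Q$-regular $Q$-Loewner metric with $Q>1$, then $Q$ is its conformal dimension, $Q<2$, and it is a carpet.

\subsection{Belyi maps and patterns}\label{ss:patterns}

Regard the closed upper half-plane $\Delta\subset\rs$ as a triangle with corners $P$. For a real Belyi map $g$, the preimage of the real circle triangulates the sphere, with vertex set $g^{-1}(P)$, and each face is mapped homeomorphically onto a closed half-plane. The $\deg g$ faces contained in $\Delta$ form the {\em pattern} of $g$. The pattern of $h\circ g$ is obtained by placing that of $h$ in each face of that of $g$. Copies in faces which share an edge are mirror images.

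The pattern of $T_d$ is obtained by cutting $[-1,1]$ into $d$ edges and coning to $\infty$. The map $b$ is invariant under the six M\"obius maps which permute $P$. Its pattern is the barycentric subdivision; corners, midpoints and center are sent to $\infty$, $1$ and $-1$. To define $L_N$, tile $\mathbb C$ by equilateral triangles with a vertex at $0$, and let $\wp$ be a meromorphic function sending each triangle conformally onto a half-plane, with vertices going to $P$. Set $L_N(\wp(w))=\wp(Nw)$. The pattern of $L_N$ is the subdivision of an equilateral triangle into $N^2$ equal ones.

For a function $u$ on the vertices of a triangulation, let $s(u,\tau)$ be its oscillation on the vertices of the face $\tau$, and put $|u|_q=(\sum_\tau s(u,\tau)^q)^{1/q}$. On the pattern of $g$ we define two capacities.
\begin{itemize}
\item $\kappa_q(g)$ is the least $|u|_q$ with $u(\infty)=1$ and $u=0$ on $[-1,1]$.
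\item $\beta_q(g)$ is the least $|u|_q$ with $u=0$ on one side issuing from $\infty$ and $u=1$ on the other. Here the vertex $\infty$ is given no value and is ignored in $s(u,\tau)$.
\end{itemize}

\subsection{A criterion}

Let $g,h$ be real Belyi maps, let $d\ge4$, and set
$$f=h\circ T_d\circ b\circ g\,.$$
The postcritical set of $f$ lies in $P$, and every point of $P$ is critical. Hence $f$ is postcritically finite and hyperbolic. Let $\TT_n$ be the triangulation of the sphere defined by $F_n=g\circ f^n$.

\begin{defn}
A vertex of $\TT_n$ is {\em special} if it lies in $P$ or has valence greater than $12$. We say $f$ is {\em well spaced} if, for all $n\ge1$, $\TT_n$ is simplicial and distinct special vertices are at graph distance at least $3$.
\end{defn}

This holds if $g=b\circ b\circ g'$ for a real Belyi map $g'$, because $\TT_n$ is then a second barycentric subdivision. It also holds if $h$ is the identity and $g=L_N$ with $N\ge3$. Indeed, the triangulation defined by $f^n$ is then simplicial, and $L_N$ adds vertices of valence $6$ and puts the old ones at distance at least $N$.

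\begin{thm}[Criterion]\label{thm:crit}
For each $q_0>1$ there is $C_0>1$ with the following property. Let $f$ be well spaced, and suppose that $q_0\le q_1<q_2$ satisfy
\begin{enumerate}
\item $d^{1/q_1}\kappa_{q_1}(g\circ h)\ge C_0$ and $d^{1/q_2}\kappa_{q_2}(g\circ h)\le 1/C_0$;
\item $C_0\,\beta_q(g\circ h)\le d\,\kappa_q(g\circ h)$ for all $q\in[q_1,q_2]$.
\end{enumerate}
Then the Julia set of $f$ is quasisymmetrically equivalent to a $Q$-regular $Q$-Loewner space, where $Q=q/(q-1)$ for some $q\in[q_1,q_2]$.
\end{thm}

\subsection{Outline of proofs}

The vertices of $\TT_n$ stand for holes of the carpet, and its edges for necks between two holes. Hypothesis (2) says that these necks are long. We take a $q$-harmonic function $v$ on the vertices, where $q$ is conjugate to the conformal dimension, and decompose its current into flow lines. The distance between two points is defined as the least flux which a path between them must cross.

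The difficulty is that this distance may collapse, since flux can cancel in a neck. An argument based on the nonplanarity of $K_{3,3}$, together with the length of the necks, shows that $v$ has comparable oscillations on adjacent faces and that this oscillation is already seen on the three vertices. Consequently {\em at least two of the three necks of every face carry a definite flux}. A path cannot avoid all such necks, so the distance does not collapse.

Several ingredients have precedents. Metrics built from energy measures appear in Kigami's work on the gasket \cite{Ki}, and their relation to attainment is developed in \cite{KM,MS}. Vanishing flux is the obstruction found in \cite{AE1,AER}. The use of $K_{3,3}$ is a quantitative form of an argument of Tutte \cite{Tu}. The reflection arguments of \S\,\ref{s:cap} and \S\,\ref{s:random} are in the tradition of \cite{BaB,BoK,KO}.

\subsection{Outline of the paper}

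Section 2 selects the exponent and constructs test functions. Section 3 contains the estimates on harmonic functions. In section 4 we build the metric and prove Theorem \ref{thm:crit}. Theorems \ref{thm:dense} and \ref{thm:random} are deduced in sections 5 and 6.

\subsection{Notation and conventions}

We always write $p=q/(q-1)$. Two faces are {\em adjacent} if they share an edge. A {\em gallery} is a sequence of faces in which consecutive ones are adjacent; we picture it as a path which avoids the vertices. Given nonnegative weights on the faces, the weight of a gallery is the sum over its distinct faces.

In sections 2--4 the hypotheses of Theorem \ref{thm:crit} are in force. We put $\eta=1/C_0$ and take it as small as needed. The letter $C$ denotes constants which depend only on $q_0$. In section 4, the constants implicit in $\lesssim$ and $\asymp$ may depend on $f$ and $q$.

\section{Capacities and test functions}\label{s:cap}

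In this section we describe the subdivision and choose $q$ so that the relevant capacities are bounded above and below at all scales.

\subsection{Tiles and kites}

The faces of $\TT_n$, $n\ge1$, are called {\em $n$-tiles}, and those of its barycentric subdivision are called {\em flags}. The {\em open star} of a vertex of $\TT_n$ is the interior of the union of the flags containing it. The {\em kite} $K_e$ of an edge $e=xy$ is the union of the four flags containing the midpoint of $e$. It is a quadrilateral with {\em tips} $x,y$. Its other diagonal, the {\em spine}, joins the centers of the two tiles containing $e$. Distinct open stars are disjoint, and so are distinct open kites. The open star of $x$ meets $K_e$ only if $x$ is a tip.

Since $F_{n+1}=(g\circ h)\circ T_d\circ b\circ F_n$, we obtain $\TT_{n+1}$ as follows. Each spine is cut into $2d$ edges by points $o_0,\ldots,o_{2d}$, which are joined to both tips. We call the arcs $xo_iy$ {\em sections}. The first and last form $\partial K_e$, and the middle one is $e$. Two consecutive sections bound a {\em slab}, which consists of two triangular {\em cells}. Each cell then receives the pattern of $g\circ h$, with the tip corresponding to $\infty$. Cells which share a side are mirror images.

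The {\em core} of $K_e$ is the union of all its slabs except the first $\lfloor d/2\rfloor$ and the last $\lfloor d/2\rfloor$. The edge $e$ cuts it into two {\em half-cores}, each with at least $d/2$ slabs.

Fix $M$, and let $G$ be the $1$-skeleton of $\TT_M$, with edges of length one. Functions on $G$ are piecewise affine and continuous. A function which is {\em free} at some vertices is defined and continuous only off them. For $X\subset\rs$, a function on $X$ means a function on $G\cap X$, and we set
$$\|u\|_X=\Big(\int_{G\cap X}|u'|^q\Big)^{1/q},\qquad \|u\|=\|u\|_{\rs}\,.$$
The quantity $\|u\|_X^q$ is additive over tiles, cells or slabs, up to a factor $2$.

\begin{prop}\label{prop:tools}
There is $q\in[q_1,q_2]$ such that the following hold in $\TT_n$ whenever $1\le n<M$.
\begin{enumerate}
\item If $H$ is a half-core with tips $x,y$, then $|u(x)-u(y)|\le C\|u\|_H$ for all $u$.
\item For each vertex $x$ there is $\phi_x:G\to[0,1]$ with $\phi_x(x)=1$, vanishing off the open star of $x$, such that $\|\phi_x\|_\tau\le C$ on each $n$-tile $\tau$.
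\item For each edge $e$ there is a function $\psi_e$ with values in $[0,1]$, free at the tips, equal to $1$ on the core and to $0$ off the open kite, such that $\|\psi_e\|\le C\eta$.
\end{enumerate}
\end{prop}

Note that if $x$ is a tip of $K_e$, then $\max(\phi_x,\psi_e)$ extends continuously to $x$.

\subsection{Extension of vertex functions}

Let $q\in[q_1,q_2]$ and $m=M-n\ge0$. The graph $G\cap\tau$ in an $n$-tile $\tau=xyz$ depends only on $m$. It has the six symmetries of the triangle, because the first step of the subdivision is barycentric. Set
$$c_m=\min\{\|u\|_\tau:\ u(x)=1,\ u(y)=0\}\,.$$

The minimizer $u$ is unique and takes values in $[0,1]$. The reflection exchanging $x$ and $y$ therefore carries it to $1-u$, so $u=1/2$ on the median through $z$. Let $w=(2u-1)_+$ on the side of this median containing $x$, and $w=0$ on the other side. Define $\phi_x$ on $\tau$ as the minimum of $w$ and of its image under the reflection fixing $x$. By symmetry these definitions agree on adjacent tiles. Extend by zero. Then $\phi_x(x)=1$, $\phi_x$ vanishes off the open star, and $\|\phi_x\|_\tau\le4c_m$.

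The functions $\psi_e$ will be constructed by induction on $m$; we write $a_m=\|\psi_e\|$. For $m=0$ we take the indicator of the open edge $e$, so that $a_0=0$.

\begin{lemma}\label{lma:ext}
Suppose the $\psi_e$ have been constructed for the value $m$. A function $u$ on the vertices of an $n$-tile $\tau$ has an extension $U$ to $\tau$, with the same maximum and minimum, such that
$$\|U\|_\tau\le C(a_m+c_m)\,s(u,\tau)\,.$$
On each side, $U$ depends only on the two end values, and is constant if they are equal. If one vertex $x_0$ is given no value, the same holds with $U$ free at $x_0$ and equal to $u(y)$ on each side $x_0y$.
\end{lemma}

\pf Suppose first that $u$ is the indicator of a set $V$ of vertices. Let $U_V$ be $0$, $\phi_x$, $\max(\phi_x,\phi_y,\psi_{xy})$ or $1$, according as $V$ is empty, $\{x\}$, $\{x,y\}$ or everything. If $x_0$ has no value, put it in $V$ and replace $\phi_{x_0}$ by $0$. The assertions follow from the supports and norms of these functions. In general take $U=\min u+\int_{\min u}^{\max u}U_{\{u>t\}}\,dt$ and use Minkowski's inequality. \qed

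\subsection{The critical exponent}

\pf (Prop.\,\ref{prop:tools}) Write $\kappa=\kappa_q(g\circ h)$, $\beta=\beta_q(g\circ h)$ and $\sigma=d^{1/q}\kappa$. Let $m\ge1$.

Given a function $u$ on a slab, subtract from it its reflection in the spine. On the cell at $x$, the result vanishes on the spine and equals $u(x)-u(y)$ at $x$. The definitions of $\kappa$ and $c_{m-1}$ show that $\kappa c_{m-1}|u(x)-u(y)|$ is at most $C$ times the norm of $u$ on the slab. Summing $q$-th powers over a half-core $H$, we get
\begin{equation}\label{eq:low}
\sigma c_{m-1}|u(x)-u(y)|\le C\|u\|_H\,,\qquad\text{hence}\qquad \sigma c_{m-1}\le Cc_m\,.
\end{equation}

In the other direction, extend a minimizer for $\kappa$ to a cell by Lemma \ref{lma:ext}. Copy it to the $2d$ cells of $\tau$ with tip $x$, and put $0$ on the other cells. This function is continuous, so
\begin{equation}\label{eq:up}
c_m\le C\sigma(a_{m-1}+c_{m-1})\,.
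\end{equation}

Now extend a minimizer for $\beta$ to a cell, leaving the tip free, and reflect in the spine. We obtain a function on a slab, with values in $[0,1]$, equal to $0$ on one section and to $1$ on the other. Using affine images of it, let $\psi_e$ rise by $1/\lfloor d/2\rfloor$ across each of the first $\lfloor d/2\rfloor$ slabs, equal $1$ on the core, and descend in the same way. By hypothesis (2),
$$a_m\le Cd^{1/q-1}\beta\,(a_{m-1}+c_{m-1})\le C\eta\sigma(a_{m-1}+c_{m-1})\,.$$
If $a_{m-1}\le c_{m-1}$, then (\ref{eq:low}) yields $a_m\le C\eta c_m\le c_m$. By induction this holds for all $m$.

Let $k_j$ be the least $|u|_q$ among vertex functions on the $j$-th subdivision of a tile $xyz$ with $u(x)=1$ and $u(y)=0$. Restriction to vertices and Lemma \ref{lma:ext} give $k_jc_m/2\le c_{m+j}\le Ck_jc_m$. Comparing with the case $m=0$, we obtain $c_jc_m/C\le c_{m+j}\le Cc_jc_m$. By Fekete's lemma there is $\lambda=\lambda(q)$ with
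$$\lambda^m/C\le c_m\le C\lambda^m\,.$$
Thus $\log\lambda$ is the uniform limit of the continuous functions $q\mapsto m^{-1}\log c_m$. By (\ref{eq:low}) and (\ref{eq:up}), $\sigma/C\le\lambda\le C\sigma$, so hypothesis (1) gives $\lambda(q_1)>1>\lambda(q_2)$. Choose $q$ with $\lambda(q)=1$. Then $\sigma$ and all the $c_m$ lie between $1/C$ and $C$, and the three assertions follow. \qed

\section{Harmonic functions}\label{s:harm}

From now until the end of section 4, $q$ is given by Proposition \ref{prop:tools}. Let $v=v_M$ minimize $\|v\|$ subject to $v(-1)=0$ and $v(1)=1$. We call $\pm1$ the {\em poles}. For a tile $\tau$, put $S(\tau)=\osc_\tau v$ and $s(\tau)=s(v,\tau)$.

The function $v$ is affine on edges. If $\{v\ge t\}$ is nonempty, then it is connected and contains the pole $1$; otherwise we could lower the energy by truncating $v$ near a component which misses that pole. The same holds for $\{v\le t\}$ and the pole $-1$. In particular, the extrema of $v$ on a tile are attained on its boundary.

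Orient the edges in the direction of increasing $v$. The Euler--Lagrange equation says that $|v'|^{q-1}$ is a flow from one pole to the other, and this flow has no cycles. Hence there is a measure $\nu$ on the set of strictly increasing edge paths between the poles, called {\em flow lines}, such that the lines through any edge have measure $|v'|^{q-1}$. A flow line is {\em direct} in $K_e$ if it has a subarc in $K_e$ joining the tips.

This section is devoted to the following estimates.

\begin{prop}\label{prop:main}
Let $\tau$ be an $n$-tile, $1\le n<M$.
\begin{enumerate}
\item If $\tau'$ is adjacent to $\tau$, then $S(\tau')\le CS(\tau)$.
\item The flow lines which meet $\tau$ off its three vertices have measure at most $C^qS(\tau)^{q-1}$.
\item $S(\tau)/C\le\|v\|_\tau\le CS(\tau)$.
\item For at least two sides $e$ of $\tau$, the lines direct in $K_e$ have measure at least $C^{-q}S(\tau)^{q-1}$.
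\end{enumerate}
\end{prop}

\subsection{Flow lines}

For any Borel set $X\subset G$, the definition of $\nu$ gives
\begin{equation}\label{eq:energy}
\|v\|_X^q=\int \operatorname{length}\,v(L\cap X)\,d\nu(L)\,.
\end{equation}

\begin{lemma}\label{lma:flow}
Let $\chi$ be a function, possibly free at some vertices, and let $\LL$ be a set of flow lines. Suppose each $L\in\LL$ has a subarc $L'$ on which $\chi$ is continuous and takes the values $0$ and $1$, and on which $v$ varies by at most $t$. Then $\nu(\LL)\le t^{q-1}\|\chi\|^q$.
\end{lemma}

\pf Let $\vartheta(z)=\nu\{L\in\LL:z\in L'\}$. Off the vertices, $\vartheta\le|v'|^{q-1}$, so $\int\vartheta^p\le\int\vartheta|v'|\le t\nu(\LL)$. By H\"older's inequality, $\nu(\LL)\le\int\vartheta|\chi'|\le(t\nu(\LL))^{1/p}\|\chi\|$. \qed

\subsection{Behavior in a kite}

The next lemma says that the tips control the middle of a kite.

\begin{lemma}\label{lma:kite}
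Let $e=xy$ be an edge of $\TT_n$, $1\le n<M$, with $v(x)\le v(y)$, and let $S=\osc_{K_e}v$.
\begin{enumerate}
\item On $e$ we have $v(x)-C\eta S\le v\le v(y)+C\eta S$.
\item The lines direct in $K_e$ have measure at least $C^{-q}(v(y)-v(x))^{q-1}-(C\eta)^qS^{q-1}$.
\end{enumerate}
\end{lemma}

\pf Call a flow line {\em stray} if it has a subarc in $K_e\setminus\{x,y\}$ joining the core to $\partial K_e$. By Lemma \ref{lma:flow} with $\chi=\psi_e$, the stray lines have measure at most $(C\eta)^qS^{q-1}$. Suppose a line which is not stray meets the core at $z\ne x,y$. Followed from $z$ in either direction, it first reaches $\partial K_e$ at a tip. It is therefore direct, and $v(x)<v(z)<v(y)$.

For (2), truncate $v$ to the interval $[v(x),v(y)]$, of length $j$. By Proposition \ref{prop:tools}(1) and (\ref{eq:energy}), $j^q$ is at most $C^qj$ times the measure of the lines meeting the core off the tips. Now discard the stray ones.

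For (1), suppose $v(z)=v(y)+t$ with $z\in e$ and $t>0$. There is an arc in $\{v\ge v(z)\}$ from $z$ to a pole. It avoids the tips and leaves $K_e$, so it has a subarc in a half-core $H$ joining the two sections which bound $H$. This subarc separates $x$ from $y$ in $H$. Let $w=(v-v(y))_+$ on the component of $G\cap H\cap\{v<v(z)\}$ containing $x$, and $w=t$ on the rest of $H$. Then $w$ is continuous, $w(x)=0$ and $w(y)=t$. Only stray lines meet $H\cap\{v>v(y)\}$, so
$$t^q\le C^q\|w\|_H^q\le t\,(C\eta)^qS^{q-1}\,.$$
Thus $t\le C\eta S$. The lower bound is symmetric. \qed

By the maximum principle on a tile, we deduce
\begin{equation}\label{eq:Ss}
S(\tau)\le s(\tau)+C\eta\max_{\tau'}S(\tau')\,,
\end{equation}
where $\tau'$ ranges over $\tau$ and the three adjacent tiles.

\subsection{Adjacent tiles}

Planarity enters in the following lemma.

\begin{lemma}\label{lma:tutte}
If $\tau,\tau'$ are adjacent $n$-tiles, $1\le n<M$, then $s(\tau')\le CS(\tau)$.
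\end{lemma}

\pf Write $\tau=x_1x_2x_3$ and $\tau'=x_1x_2y$, where $x_1$ is not special. Put $u=v-v(x_1)$ and $\delta=S(\tau)$. It suffices to show that $|u(y)|\le C\delta$, and we may assume $u(y)\ne0$.

\medskip\noindent{\bf Three corridors.}
Let $\pi_1,\pi_2$ be the edges $x_1y$, $x_2y$. Let $\pi_3$ be the arc of the link of $x_1$ which joins $x_3$ to $y$ and avoids $x_2$. These paths meet only at $y$, have at most ten edges each, and contain no side of $\tau$. At most one of their vertices is special. So we may write $\{1,2,3\}=\{i,j,k\}$, where $\pi_i\cup\pi_j$ has no special vertex other than possibly $y$.

For $r=i,j$, let $\zeta_r$ be the maximum of the $\psi_e$ over the edges of $\pi_r$ and of the $\phi_x$ over its vertices $x\ne y$. Set
$$\chi_i=(2\zeta_i-1)_+\,,\qquad\chi_j=(2\zeta_j-1)_+\,,\qquad\chi_k=\big(1-2\max(\zeta_i,\zeta_j,\psi_{x_ix_j})\big)_+\,.$$
These functions are free only at $y$, and $\|\chi_r\|\le C$. The three open sets $Y_r=\{\chi_r>0\}\subset G\setminus\{y\}$ are disjoint. Let $Z_r$ be the union of the cores of the edges of $\pi_r$, with $y$ removed. Then $\chi_r=1$ on $Z_r$.

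Let $o$ be the midpoint of $x_ix_j$. Join $o$ to $x_i$ and $x_j$ by the half-edges $\alpha_i,\alpha_j$, and to $x_k$ by the median $\alpha_k$ of $\tau$. These arcs lie in $G\cap\tau$. From the supports of the $\phi_x$ and $\psi_e$, and since $\psi_{x_ix_j}=1$ on $x_ix_j$, the arc $\alpha_r$ misses $Y_{r'}$ whenever $r'\ne r$.

For $\delta<t<|u(y)|$, let $W_r=W_r(t)$ be the component of $Y_r\cap\{|u|<t\}$ containing $x_r$.

\medskip\noindent{\sc Claim.---} {\it For each such $t$ there is $r$ with $\|v\|_{W_r\cap Z_r}\le Ct$.}
\medskip

Let $V^\pm=\{\pm u\ge t\}$. We first find $r$ such that $W_r$ contains no pole and $\overline{W_r}$ misses $V^+$ or $V^-$. If one of $V^\pm$ is empty, take any $r$ for which $Y_r$ contains neither pole. Otherwise $V^+$ and $V^-$ are connected and contain the poles. The six sets
$$\{o\},\quad V^+,\quad V^-,\qquad W_r\cup(\alpha_r\setminus\{o\})\quad(r=1,2,3)$$
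are then disjoint and connected. If every $\overline{W_r}$ met both $V^+$ and $V^-$, they would form a $K_{3,3}$ minor in a subdivision of the planar graph $G$. So $r$ exists.

Say $\overline{W_r}$ misses $V^-$; the other case is symmetric. Follow a flow line downward from a point of $W_r\cap Z_r$. It ends at a pole, so it has a first point $z$ outside $W_r$. We have $|u(z)|<t$. Hence $z\ne y$ and $z\notin Y_r$, that is, $\chi_r(z)=0$. By Lemma \ref{lma:flow}, the lines meeting $W_r\cap Z_r$ have measure at most $(2t)^{q-1}C^q$. The claim follows from (\ref{eq:energy}).

\medskip\noindent{\bf Summing over levels.}
Suppose $2^{\ell+1}\delta\le|u(y)|$, and put $t_m=2^{-m}|u(y)|$ for $1\le m\le\ell$. One index $r$ satisfies the claim for all $t_m$ with $m$ in a set $I$ of size at least $\ell/3$. For $m\in I$ define $w_m$ on $Z_r\cup\{y\}$ by
$$w_m=\max(|u|/t_m,1/2)\ \text{ on }W_r(t_m),\qquad w_m=1\ \text{ elsewhere}.$$
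Since $Z_r\subset Y_r$ and $|u(y)|>t_m$, this function is continuous. It satisfies $w_m(y)-w_m(x_r)=1/2$ and $\|w_m\|_{Z_r}\le C$. The derivatives of the $w_m$ are carried by the disjoint sets $\{t_m/2<|u|<t_m\}$. Apply Proposition \ref{prop:tools}(1) to $\sum_Iw_m$ along the edges of $\pi_r$. We get $|I|/2\le C|I|^{1/q}$. As $q\ge q_0>1$, this bounds $\ell$. \qed

\subsection{Proof of the estimates}

\pf (Prop.\,\ref{prop:main}) Let $\Lambda\ge2$ be twice the constant of Lemma \ref{lma:tutte}. Choose an $n$-tile $\tau_*$ maximizing $\Lambda^{-\operatorname{dist}(\tau,\tau_*)}S(\tau_*)$, where distance is measured by galleries. Then $S(\tau_*)>0$, and the neighbors of $\tau_*$ satisfy $S\le\Lambda S(\tau_*)$. If $\tau_*\ne\tau$, then a neighbor closer to $\tau$ satisfies $S\le S(\tau_*)/\Lambda$. Lemma \ref{lma:tutte} and (\ref{eq:Ss}) then give
$$S(\tau_*)\le(1/2+C\eta\Lambda)\,S(\tau_*)\,,$$
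which is false for small $\eta$. So $\tau_*=\tau$, which proves (1). Now (\ref{eq:Ss}) yields
\begin{equation}\label{eq:S2s}
S(\tau)\le2s(\tau)\,.
\end{equation}

For (2), write $\tau=xyz$ with $y,z$ not special. Let $\chi=1$ on $\tau$, and let $\chi$ be the maximum of $\phi_y,\phi_z,\psi_{xy},\psi_{yz},\psi_{zx}$ elsewhere. This function is free only at $x$, has norm at most $C$, and vanishes at any pole other than $x$. By (1), $v$ oscillates by at most $CS(\tau)$ on its support. From a point of $\tau\setminus\{x\}$, a flow line avoids $x$ in at least one of its two directions. Lemma \ref{lma:flow} gives (2).

The upper bound in (3) follows from (2) and (\ref{eq:energy}). The lower bound follows from (\ref{eq:S2s}) and Proposition \ref{prop:tools}(1).

Finally, on at least two sides of $\tau$ the end values of $v$ differ by at least $s(\tau)/2\ge S(\tau)/4$. The oscillation of $v$ on their kites is at most $CS(\tau)$. For small $\eta$, Lemma \ref{lma:kite}(2) gives (4). \qed

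\section{The minimizing metric}\label{s:metric}

Here we prove Theorem \ref{thm:crit}, with $Q=p$. Let $J$ be the Julia set of $f$.

\subsection{Tiles and the spherical metric}

Since $f$ is postcritically finite, $J$ is connected, and each Fatou component contains exactly one point which lands on an attracting cycle. The vertices of $\TT_n$ are such points. So no vertex lies in $J$, and every edge meets $J$. Two $n$-tiles with a common point in $J$ are equal or adjacent.

For each $z\in J$ fix nested tiles $\tau_1(z)\supset\tau_2(z)\supset\cdots$ containing $z$. For $z\ne z'$, let $n(z,z')$ be the least $n\ge1$ such that $\tau_n(z)$ and $\tau_n(z')$ are neither equal nor adjacent. Put $r_n(z)=1/|F_n'(z)|$. Distances and derivatives are spherical. By hyperbolicity, $r_{n+k}(z)/r_n(z)$ lies between two decaying exponentials in $k$, up to constants.

\begin{lemma}\label{lma:koebe}
If $\tau$ is an $n$-tile and $z,z'\in\tau\cap J$, then $|z-z'|\lesssim r_n(z)\asymp r_n(z')$. For all distinct $z,z'\in J$, we have $|z-z'|\asymp r_{n(z,z')}(z)$.
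\end{lemma}

\pf The map $F_n$ is a covering over $\rs\setminus P$, and $F_n(J)=g(J)$ is a compact subset of $\rs\setminus P$. Two points of $g(J)$ in a closed half-plane are joined in that half-plane by a path of bounded length which stays away from $P$. Lifting it to $\tau$ and applying Koebe's theorem gives the first assertion. As every edge meets $J$, it follows that $n(z,z')$ is finite and that the upper bound in the second assertion holds.

A disk of small fixed radius about $F_n(z)$ avoids $P$. Its lift at $z$ meets only one $n$-tile or two adjacent ones, and it contains a ball about $z$ of radius $\asymp r_n(z)$. This gives the lower bound. \qed

\subsection{Measure and distance}

For an $n$-tile $\tau$, let $\mu_M(\tau)$ be the sum of $\|v_M\|_{\tau'}^q$ over the $M$-tiles $\tau'\subset\tau$. By Proposition \ref{prop:main}(3), $\mu_M(\tau)\asymp S(\tau)^q$. Since $v_M$ has oscillation $1$, Proposition \ref{prop:main}(1) shows that for fixed $\tau$ these numbers stay away from $0$ and $\infty$. Restrict $M$ to a subsequence along which they converge for all $\tau$, and write the limits as $\theta(\tau)^Q$. Thus
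\begin{equation}\label{eq:theta}
\theta(\tau)\asymp S(\tau)^{q-1}\quad\text{for all large }M\,.
\end{equation}

Adjacent tiles have comparable $\theta$, and $\theta^Q$ is additive under subdivision. Hence the ratio of $\theta$ on a tile to $\theta$ on its parent stays in a compact subinterval of $(0,1)$. We write $\theta_n(z)=\theta(\tau_n(z))$.

The numbers $\theta^Q$ define a measure on nested sequences of tiles. By Lemma \ref{lma:koebe}, each such sequence determines one point of $J$. Let $\mu$ be the image measure. Then $\mu(\tau\cap J)\asymp\theta(\tau)^Q$.

The {\em flux} of a gallery of $M$-tiles is the measure of the set of flow lines which contain a side of one of its tiles. Let $\varrho_M(z,z')$ be the least flux of a gallery from $\tau_M(z)$ to $\tau_M(z')$, and set
$$\varrho(z,z')=\limsup_M\varrho_M(z,z')\,.$$
This function is symmetric and satisfies the triangle inequality.

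\begin{prop}\label{prop:metric}
For $z\ne z'$ we have $\varrho(z,z')\asymp\theta_{n(z,z')}(z)$. The function $\varrho$ is a metric on $J$, quasisymmetrically equivalent to the spherical one, and $(J,\varrho,\mu)$ is $Q$-regular.
\end{prop}

\pf If $\tau_n(z)$ and $\tau_n(z')$ are joined by a gallery of $n$-tiles of bounded length, take an $M$-gallery inside it. Proposition \ref{prop:main}(2) and (\ref{eq:theta}) give $\varrho(z,z')\lesssim\theta_n(z)$. This proves the upper bound. It also shows that $\varrho(z,z)=0$, and that $\tau\cap J$ has $\varrho$-diameter $\lesssim\theta(\tau)$.

For the lower bound, let $n=n(z,z')$ and let $M$ be large. Represent a gallery from $\tau_M(z)$ to $\tau_M(z')$ by a path $\gamma$. Its last point in $\tau_n(z)$ lies on a side $e=xy$. Let $H$ be the half of $K_e$ on the other side of $e$. The path must leave $H$, so it crosses $H$ from $e$ to the opposite section. Hence $\gamma$ meets every path in $H$ from $x$ to $y$.

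Choose a slab of $H$ other than the first and the last. In each of its $(n+1)$-tiles, mark two sides given by Proposition \ref{prop:main}(4). The two marked sides of a tile connect its three vertices, so the marked sides connect $x$ to $y$. Their kites lie in $H$. If each of these kites contained an arc between its tips missing $\gamma$, we could join $x$ to $y$ in $H\setminus\gamma$. So, for some marked side, every direct flow line meets $\gamma$. The flux of the gallery is therefore $\gtrsim\theta_n(z)$.

Thus $\varrho$ is a metric. Both $\theta_{n+k}(z)/\theta_n(z)$ and $r_{n+k}(z)/r_n(z)$ lie between decaying exponentials in $k$, so Lemma \ref{lma:koebe} gives quasisymmetry. Finally, for a fixed $k$ and all $n>k$, the $\varrho$-ball of radius $\theta_n(z)$ about $z$ contains $\tau_{n+k}(z)\cap J$ and lies in the union of $\tau_{n-k}(z)$ and its neighbors. Its measure is therefore comparable to $\theta_n(z)^Q$. \qed

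\subsection{The Loewner property}

We use a discrete coarea inequality. Given a vertex function $u$ and a level $t$, call an edge or a face {\em mixed} if it has a vertex with $u>t$ and a vertex with $u\le t$.

\begin{lemma}\label{lma:coarea}
In a triangulated disk, let $\alpha$ be a boundary arc at whose ends $u$ equals $0$ and $1$, and let $w$ be a weight on the faces. For some $t\in(0,1)$, a gallery of mixed faces, of weight at most $\|w\|_{\ell^p}|u|_q$, joins an edge of $\alpha$ to a mixed boundary edge not in $\alpha$.
\end{lemma}

\pf A mixed face has exactly two mixed edges. So the mixed faces form disjoint galleries, each of which is closed or ends at two mixed boundary edges. For $t\in(0,1)$ the arc $\alpha$ has an odd number of mixed edges, so one gallery has exactly one end in $\alpha$. The integral over $t$ of the total weight of the mixed faces is at most $\sum w(\tau)s(u,\tau)\le\|w\|_{\ell^p}|u|_q$. \qed

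\pf (Theorem \ref{thm:crit}) It remains to check (L1) for $\varrho$. Let $B,B'$ be $R$-balls with centers $z,z'$, at distance at most $AR$. We may assume they are disjoint, and we let constants depend on $A$. For $n=n(z,z')+k$, with $k$ a large constant, we have $\tau_n(z)\cap J\subset B$ and $\tau_n(z')\cap J\subset B'$. A shortest gallery $\tau^0,\ldots,\tau^\ell$ between these two tiles has $2\le\ell\lesssim1$, and its tiles have $\theta\asymp R$. Let $Y=J\cap\bigcup\tau^i$.

Glue $\tau^1,\ldots,\tau^{\ell-1}$ along the edges crossed by the gallery to form an abstract strip. Give the value $1$ to its left vertices and $0$ to its right vertices. The extension $U$ of Lemma \ref{lma:ext} is constant on the left boundary and on the right boundary. On the $M$-tiles of the strip it satisfies $|U|_q\lesssim1$, uniformly in $M$.

Let $\varphi\in L^Q(\mu)$ be lower semicontinuous and bounded away from zero. Give each $M$-tile $\tau$ the weight $\theta(\tau)\inf_{\tau\cap J}\varphi$. By Lemma \ref{lma:coarea}, some gallery of distinct $M$-tiles joins the two ends of the strip and has weight $\lesssim\|\varphi\|_{L^Q(Y)}$. Pick a point of $J$ on its two end edges and on each edge it crosses. This gives chains from $\tau^0\cap J$ to $\tau^\ell\cap J$ whose step in a tile $\tau$ is $\lesssim\theta(\tau)$. Their lengths are bounded, and their steps tend to zero as $M\to\infty$. By the Arzel\`a--Ascoli argument, a subsequence converges to a rectifiable curve $\gamma$ from $B$ to $B'$ with
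$$\int_\gamma\varphi\,ds\lesssim\|\varphi\|_{L^Q(Y)}\,.$$
Indeed, this bound holds for the integral of each nonnegative continuous function below $\varphi$, and we conclude by monotone convergence.

Now let $\rho\ge0$ be a Borel function with $\|\rho\|_{L^Q}<\ep$. Choose a lower semicontinuous $\rho_1\ge\rho$ with the same bound, and take $\varphi=\rho_1/\ep+1/R$. Then $\|\varphi\|_{L^Q(Y)}\lesssim1$, so $\gamma$ has length $\lesssim R$ and $\int_\gamma\rho\,ds\lesssim\ep$. If $\ep$ is a small constant, $\rho$ is not admissible for the curves of length $\lesssim R$ joining $B$ to $B'$. This proves (L1). \qed

\section{Latt\`es subdivisions}

\pf (Theorem \ref{thm:dense}) We apply Theorem \ref{thm:crit} with $q_0=2$, $g=L_N$ and $h$ the identity. Implicit constants in this section are absolute.

The vertices of the pattern lie in rows $j=0,\ldots,N$, counted from $\infty$. Row $j$ has $j+1$ vertices, and $2j+1$ faces lie between rows $j$ and $j+1$. For $j\ge1$, give the vertices of row $j$ the values $0,1/j,\ldots,1$. The oscillation on each face between rows $j$ and $j+1$ is at most $1/j$, so
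$$\beta_q\le\beta_2\lesssim(\log N)^{1/2}\qquad(q\ge2)\,.$$

For any $u$, the averages over rows $j$ and $j+1$ differ by $\lesssim(j+1)^{-1}\sum s(u,\tau)$, the sum being over the faces between them. By the Cauchy--Schwarz inequality, $\kappa_2\gtrsim(\log N)^{-1/2}$. Using H\"older's inequality for the lower bound and an affine function for the upper bound, we get
\begin{equation}\label{eq:flat}
N^{2/q-1}(\log N)^{-1/2}\lesssim\kappa_q\le N^{2/q-1}\qquad(q\ge2)\,.
\end{equation}

The function $\sigma(q)=d^{1/q}\kappa_q$ is continuous and decreasing. If $C_1$ is large, then $\sigma(2)>C_0$ and $\lim_{q\to\infty}\sigma(q)\le1/N<1/C_0$. Define $q_1,q_2>2$ by $\sigma(q_1)=C_0$ and $\sigma(q_2)=1/C_0$. On $[q_1,q_2]$ we have $d\kappa_q\ge d^{1/2}/C_0\ge C_0\beta_q$, again if $C_1$ is large. So Theorem \ref{thm:crit} and \S\,\ref{ss:loewner} apply.

For $q\in[q_1,q_2]$, (\ref{eq:flat}) gives $q^{-1}\log(dN^2)=\log N+O(\log\log N)$. Since $1/Q=1-1/q\ge1/2$, the formula for $Q$ follows. Finally, for $\alpha>0$ and $d=\lceil N^\alpha\rceil$, the dimension tends to $(\alpha+2)/(\alpha+1)$ as $N\to\infty$. These limits fill $(1,2)$. \qed

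\section{Random compositions}\label{s:random}

A long random composition contains the factor $T_d\circ b\circ b\circ b$ for any fixed $d=2^r$. To apply the criterion, we must bound $\beta_q/\kappa_q$ for the rest of the composition independently of its length. We first establish recursive inequalities for patterns and then apply them along a random sequence. In this section $g,h$ denote arbitrary real Belyi maps, and we often omit the index $q$.

\subsection{Recursive inequalities}

Let $\kappa^-(g)$ be the least $|u|_q$ among functions taking the values $0$ and $1$ at two corners. Consider triples $(\lambda_x)_{x\in P}$ of nonnegative vertex functions with sum $1$, where $\lambda_x$ vanishes on the side opposite to $x$. Let $E(g)$ be the least value of $\sum_x|\lambda_x|_q$. Then
$$1/\deg g\le\kappa^-(g)\le\kappa(g)\le E(g)\le3\deg g\,.$$

A vertex function $u$ for $g$ can be {\em interpolated} to one for $h\circ g$: on each face $\tau$ take $\sum u(x)\lambda_x$, using an optimal triple for $h$. The result has norm at most $E(h)s(u,\tau)$ on $\tau$. Interpolation and restriction give
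\begin{equation}\label{eq:mult}
\kappa^-(h\circ g)\ge\kappa^-(h)\kappa^-(g)\,,\qquad\kappa^-(h)E(g)\le E(h\circ g)\le E(h)E(g)\,.
\end{equation}

Now let $q>1$. The definition of $\beta$ makes sense at each corner; let $\beta^+$ be the largest of the three values. A weight {\em blocks} a corner if every gallery joining the two sides at that corner has weight at least $1$. Let $\omega(g)$ be the least number such that each corner is blocked by a weight of $\ell^p$-norm at most $\omega(g)$. Applying Lemma \ref{lma:coarea} to the sum of three such weights, we get
\begin{equation}\label{eq:omega}
\kappa^-\ge1/(3\omega)\,.
\end{equation}

\begin{lemma}\label{lma:rec}
Let $D$ be the least local degree of $g$ on $P$. With an absolute constant $C$,
\begin{enumerate}
\item $\beta^+(h\circ g)\le D^{-1/p}\beta^+(h)+2\deg(g)\,E(h)$;
\item $\omega(h\circ g)\le D^{-1/q}\omega(h)+C\deg(g)/E(h\circ b)$.
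\end{enumerate}
\end{lemma}

\pf Fix a corner $x$. The pattern of $g$ has a fan of $k\ge D$ faces at $x$.

(1) On this fan, let $\bar u$ rise from $0$ to $1$ by steps of $1/k$, using in each face an affine image of the minimizer for $h$ at the corner $g(x)$. Its norm is at most $k^{-1/p}\beta^+(h)$. Let $\lambda$ be the interpolation of the indicator of $x$. Let $\xi$ be the interpolation of the indicator of the remaining vertices on the side where the value $1$ is required. The function $\lambda$ vanishes on all edges and faces of the pattern of $g$ which do not contain $x$, so $\lambda\bar u+\xi$ is well defined off $x$. It has the required boundary values, and its norm is at most $|\bar u|_q+|\lambda|_q+|\xi|_q$.

(2) Call a set of faces in the pattern of $h$ a {\em tripod} if it is gallery-connected and has an edge on each of the three sides. For a random tripod, let $\pi(\tau)$ be the probability that it contains $\tau$. Choose the law so as to minimize $Y=\|\pi\|_{\ell^q}$. The first variation shows that $w=\pi^{q-1}/Y^q$ gives weight at least $1$ to every tripod. Moreover $\|w\|_{\ell^p}=1/Y$.

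We claim that $E(h\circ b)\le CY$. Given a corner $y$, copy a tripod into the four faces of the barycentric subdivision which do not contain $y$. By mirror symmetry the union is gallery-connected, so it contains a simple gallery joining the two sides at $y$. This gallery separates the two barycentric faces at $y$ from the side opposite to $y$. Average the indicator of the vertices lying on the same side of it as $y$. We obtain a function with values in $[0,1]$ and norm at most $4Y$, equal to $1$ on the two faces at $y$ and to $0$ on the opposite side. The three functions so obtained have sum at least $1$. Dividing by this sum proves the claim.

Now put $w$ in every face of the pattern of $g$. In each face of the fan, add $1/k$ times an optimal weight blocking $g(x)$. The total norm is at most $\deg(g)/Y+k^{-1/q}\omega(h)$. We check that this weight blocks $x$.

Take a gallery joining the two sides at $x$. Consider the edges of the pattern of $g$ which it meets, including at its ends. If their images under $g$ include all three sides of $\Delta$, then the gallery folds onto a tripod, so it has weight at least $1$. Otherwise these images have a common corner $y$. Each face has exactly one vertex over $y$, so all these edges share one vertex. It lies on both sides at $x$, hence equals $x$. The gallery then crosses every face of the fan between its two edges at $x$, and gains at least $1/k$ in each. \qed

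\subsection{Regular sequences}

Let $\delta>0$ be the probability of $b$. For a sequence $(f_i)$ in $\BB$, write $f_{j,k}=f_k\circ\cdots\circ f_{j+1}$, and let $\#(j,k)$ be the number of indices $i\in(j,k]$ with $f_i=b$. A finite or infinite sequence is {\em $(K,\ep)$-regular at $q$} if, for all $0\le j\le k$ in its range,
$$E_q(f_{j,k})\le Ke^{\ep k},\qquad E_q(f_{0,k})\ge K^{-1}e^{-\ep k},\qquad\#(j,k)\ge\delta(k-j)-\ep k-K\,.$$

\begin{lemma}\label{lma:regular}
Let $I\subset(1,\infty)$ be compact. There is $\ep_0>0$ such that for each $K$ there is $K'$ with the following property. If $f_1,\ldots,f_n$ is $(K,\ep_0)$-regular at $q\in I$ and $f_n=b$, then $\beta_q(f_{0,n})$ and $E_q(f_{0,n})$ are at most $K'\kappa_q(f_{0,n})$.
\end{lemma}

\pf Constants denoted $A$ depend only on $\BB$, $\delta$ and $I$. Those denoted $K'$ may also depend on $K$. By regularity, an interval of indices ending at $i$ which contains at most one $b$ has length at most $A\ep_0i+K'$.

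Suppose $j<k$ and $f_k=b$. Cut $(j,k]$ after each occurrence of $b$, and apply Lemma \ref{lma:rec}(2) to the successive pieces. Each piece has $D\ge2$. If a piece ends at $i$, then its degree is at most $K'e^{A\ep_0i}$, and $f_{i,k}\circ b=f_{i-1,k}$. Therefore
$$\omega(f_{j,k})\le K'\sum_{j<i\le k}\frac{2^{-\delta(i-j)/q}\,e^{A\ep_0i}}{E(f_{i-1,k})}\,;$$
the final term of the recursion is absorbed in the term $i=k$. By (\ref{eq:mult}), $E(f_{j,k})\le Ke^{\ep_0i}E(f_{i-1,k})$. For small $\ep_0$ we may sum the geometric series, and (\ref{eq:omega}) gives
\begin{equation}\label{eq:Ek}
E(f_{j,k})\le K'e^{A\ep_0j}\,\kappa^-(f_{j,k})\,.
\end{equation}
This also holds if $j=k$. The case $(j,k)=(0,n)$ is the assertion about $E$.

If $f_j=b$, then (\ref{eq:Ek}) and regularity give $\kappa^-(f_{0,j})\ge e^{-\ep_0j}/K'$. By (\ref{eq:Ek}) and (\ref{eq:mult}), it follows that
$$E(f_{j,n})\le K'e^{A\ep_0j}\,\frac{\kappa^-(f_{0,n})}{\kappa^-(f_{0,j})}\le K'e^{A\ep_0j}\,\kappa^-(f_{0,n})\,.$$
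The last bound extends to all $j\le n$. Indeed, the next occurrence of $b$ is at an index $j'\le2j+K'$, and $E(f_{j,n})\le Ke^{\ep_0j'}E(f_{j',n})$. Finally, applying Lemma \ref{lma:rec}(1) one map at a time, we get
$$\beta(f_{0,n})\le A\sum_{j=0}^n2^{-\#(0,j)/p}E(f_{j,n})\le K'\kappa^-(f_{0,n})\sum_{j\ge0}2^{-\delta j/p}e^{A\ep_0j}\,.$$
The series converges if $\ep_0$ is small. \qed

\subsection{Almost sure attainment}

\pf (Theorem \ref{thm:random}) By (\ref{eq:mult}) and Kingman's subadditive ergodic theorem, for each $q\ge1$ the sequence $n^{-1}\log E_q(f_{0,n})$ converges almost surely and in mean to a finite constant $\chi(q)$. For $q\le q'$ we have $E_{q'}(g)\le E_q(g)\le(\deg g)^{1/q-1/q'}E_{q'}(g)$. So $\chi$ is continuous and nonincreasing.

We check that $\chi$ changes sign. A gallery joining two sides of a pattern has at least one face, and at least two for the pattern of $b$. By Lemma \ref{lma:coarea} with $w=1$, we have $\kappa_1^-\ge1$ always, and $\kappa_1^-(b)\ge2$. Hence $\chi(1)\ge\delta\log2>0$. On the other hand, interpolation never increases the largest oscillation on a face, and affine interpolation to the barycentric subdivision multiplies it by at most $2/3$. Thus
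$$E_q(f_{0,n})\le3(\deg f_{0,n})^{1/q}(2/3)^{\#(0,n)}\,,$$
and $\chi(q)<0$ for large $q$.

Fix a compact interval $I\subset(1,\infty)$ on which $\chi$ changes sign. Let $C_0$ be given by Theorem \ref{thm:crit} for $q_0=\min I$, and $\ep_0$ by Lemma \ref{lma:regular}. Choose a small $\ep\in(0,\ep_0/2]$, and $q_1<q_2$ in $I$ with $\chi(q_1)=\ep/2$ and $\chi(q_2)=-\ep/2$.

Almost surely, there is $K$ such that $(f_i)$ is $(K,\ep)$-regular at every $q\in[q_1,q_2]$. Indeed, the third condition follows from the strong law of large numbers. By monotonicity the second need only be checked at $q_2$, where it follows from the value of $\chi(q_2)$. The first need only be checked at $q_1$. Choose $\ell$ so that the mean of $\log E_{q_1}(f_{0,\ell})$ lies in $(0,3\ep\ell/4)$. Split $(j,k]$ into blocks $(m\ell,(m+1)\ell]$ and at most two shorter pieces. By (\ref{eq:mult}) and the strong law for these independent blocks, $\log E_{q_1}(f_{j,k})\le3\ep k/4+o(k)$, uniformly in $j\le k$.

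Fix $K$ for which this regularity has positive probability. Take $K'$ from Lemma \ref{lma:regular}, and fix $r\ge2$ with $d=2^r\ge C_0K'$. For an index $i$, consider the following two events:
\begin{itemize}
\item the $r+3$ terms ending with $f_i$ are $b,b,b,T_2,\ldots,T_2$, in this order;
\item the sequence $f_{i+1},f_{i+2},\ldots$ is $(K,\ep)$-regular at every $q\in[q_1,q_2]$.
\end{itemize}
They are independent and have positive probability. By ergodicity of the shift, almost surely both occur for some $i$. Fix such an $i$. For $n>i$,
$$f_{0,n}=h\circ T_d\circ b\circ g\,,\qquad h=f_{i,n},\quad g=f_{0,i-r-1}\,.$$
The map $g$ does not depend on $n$ and has the form $b\circ b\circ g'$. So $f_{0,n}$ is well spaced.

The map $g\circ h$ is the composition of the sequence $f_{i+1},\ldots,f_n,f_1,\ldots,f_{i-r-1}$, which ends with $b$. By (\ref{eq:mult}), appending the fixed terms of $g$ changes $\log E$ and $\#$ by bounded amounts, and only for $k>n-i$. So for large $n$ this sequence is $(K,2\ep)$-regular at every $q\in[q_1,q_2]$. Lemma \ref{lma:regular} then gives
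$$C_0\,\beta_q(g\circ h)\le d\,\kappa_q(g\circ h)\,,\qquad E_q(g\circ h)/K'\le\kappa_q(g\circ h)\le E_q(g\circ h)\,.$$
The first inequality is hypothesis (2) of Theorem \ref{thm:crit}. By the second and (\ref{eq:mult}), $n^{-1}\log\kappa_q(g\circ h)$ tends almost surely to $\chi(q)$ for $q=q_1,q_2$. Hence hypothesis (1) holds for large $n$. Theorem \ref{thm:crit} and \S\,\ref{ss:loewner} complete the proof. \qed

\end{document}
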